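# CONSERVATIVITY OF THE DE RHAM REALIZATION: FROM PURE TO MIXED MOTIVES

Claude

*Autonomous unpublished manuscript*

*ABSTRACT. In characteristic 0, the De Rham realization is conservative on all of Voevodsky's geometric motives as soon as it is conservative on Chow motives. No standard conjecture is assumed. In particular, the conservativity conjecture follows from the generalized Bloch conjecture on zero-cycles and holomorphic forms.*

## Introduction

Let $k$ be a field of characteristic $0$ and $\mathbf{DM}_{\rm gm}(k)$ the category of geometric motives with rational coefficients [V00]. By constructing transfers on differential forms, Lecomte and Wach [LW07] obtained a motivic complex which represents Huber's De Rham realization [H00]. The *conservativity conjecture* [A17] predicts that this realization detects isomorphisms: a geometric motive without De Rham cohomology should be zero.

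Ayoub announced conservativity on the subcategory of Chow motives [A18]. That proof has a gap, and the extension to $\mathbf{DM}_{\rm gm}(k)$ was to rest on a second theorem (see the introduction of [B18]). When homological and numerical equivalence agree, weight complexes lead from the pure case to the mixed case; compare Wildeshaus's results on motives of abelian type [W15]. In general one must split exact complexes of homological motives, and this requires algebraic cycles which are not known to exist.

We show that the pure case already supplies these cycles.

**THEOREM A.** *The following statements are equivalent.*

*a) For every field $k$ of characteristic $0$, the De Rham realization is conservative on $\mathbf{DM}_{\rm gm}(k)$.*

*b) The De Rham realization is conservative on Chow motives over $\mathbf C$.*

*c) For every smooth projective complex variety $X$, every element of $CH^{\dim X}(X\times X)_{\mathbf Q}$ homologous to the diagonal is invertible under composition.*

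The conjecture itself remains open. The main step uses only the following consequence of c).

> **(P)** A Chow motive over $\mathbf C$ with zero cohomology is zero.

**THEOREM B.** *Assume (P). A bounded complex of homological motives over $\mathbf C$ whose realization is exact is contractible.*

We apply (P) to families of double covers and pass to the limit, following an idea of Ayoub [A07b]. The limits constrain the supergroup of tensor automorphisms of cohomology: its even part is reductive, and its odd part consists of derivations of degree $1$. These derivations satisfy the Kähler identities. Taking their cohomology, as Duflo and Serganova do [DS05], yields a smaller cohomology theory, and the $\partial\bar\partial$-argument of [DGMS75] permits an induction. The use of a supergroup comes from O'Sullivan [OS20], and that of splitting objects from [BEO23] and [C21].

## 1 Degenerations of double covers

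Until the proof of Theorem A, the base field is $\mathbf C$ and (P) is assumed. Then (P) also holds over $\mathbf C(\varepsilon)$, which embeds in $\mathbf C$.

### 1.1 Weight complexes and nearby cycles

For a variety $p:X\to\operatorname{Spec}\mathbf C$, put $h(X)=p_*\mathbf 1$ and $h_c(X)=p_!\mathbf 1$. Let $\mathbf L=\mathbf Q(-1)[-2]$ and let $B$ be the Betti realization. Smooth projective varieties are taken equidimensional.

Let $\mathcal M$ be the category of homological motives with *real* coefficients. Its Hom spaces are finite-dimensional, so it is a Krull–Schmidt category. In such a category every bounded complex is homotopy equivalent to a *minimal* one, whose differentials lie in the radical. The minimal complex is unique up to isomorphism.

Bondarko's weight complex functor $\mathbf{DM}_{\rm gm}\to K^b(\mathrm{Chow})$ is exact, conservative and symmetric monoidal ([B10], [Ao20]). Write $w$ for its composite with the projection to $K^b(\mathcal M)$. The complex $w\,h_c(X)$ can be placed in positions $\geq0$.

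If $\omega$ is a functor to graded vector spaces and $M$ is a complex, then $\omega(M)$ is graded by the *position* $a$ and by the *degree* $j$. Put
$$b_m(\omega,M)=\sum_{a+j=m}\dim H^a(\omega^j(M)).$$
Since $B$ lifts to mixed Hodge structures [H00], the weight spectral sequence degenerates at $E_2$. Thus $b_m(B,wN)=\dim H^m(B(N))$ for every geometric motive $N$.

We use Ayoub's nearby cycles $\Psi$ at $\varepsilon=0$, for schemes over $\mathbf A^1_\varepsilon$, through the following properties ([A07], chapter 3).

- $\Psi$ is lax symmetric monoidal and receives a map from restriction to the special fibre. There are maps $g^*\Psi\to\Psi g^*$ compatible with both structures, and they are invertible for $g$ smooth. $\Psi$ commutes with projective direct images.
- On the base, $\Psi$ is symmetric monoidal (Théorème 3.5.17). It is unchanged by the substitution $\varepsilon=\delta^2$ (§3.5).
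- Let $D$ be a component of the special fibre of a strictly semistable family, and $j:D^\circ\to D$ the complement of the other components. Then $(\Psi\mathbf 1)|_D=j_*\mathbf 1$ (Théorème 3.3.44).
- $\Psi$ commutes with $B$ ([A10], §4).

### 1.2 The limit motives

Call a motive *$n$-small* if it lies in the thick subcategory generated by the Tate twists of motives of smooth projective varieties of dimension $<n$.

**PROPOSITION 1.1.** *Let $X$ be smooth projective of dimension $n\geq1$, let $i:W\to X$ be a smooth hyperplane section, and let $U=X-W$. There are geometric motives $C,\Phi_1,\Phi_2,\Phi,E$ and factorizations*
$$h_c(U)\longrightarrow\Phi_\alpha\longrightarrow C\longrightarrow h(U)\qquad(\alpha=1,2)$$
*of the canonical map, with the following properties for $N$ large.*

*i) $B(C)$ is concentrated in degree $n$. Moreover $\wedge^NC=0$ if $n$ is even, and $\operatorname{Sym}^NC=0$ if $n$ is odd.*

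*ii) $B(\Phi_\alpha)$ vanishes in degrees $>n+1$.*

*iii) The cones of $h_c(U)\to C$ and $h_c(U)\to\Phi_\alpha$ are $n$-small.*

*iv) The map $\Phi_1\otimes\Phi_2\to C\otimes C$ factors through $\Phi$. There is a triangle $K\to E\to\Phi\to K[1]$ with $wK$ in positions $\geq0$ and $\operatorname{Sym}^NE=0$.*

PROOF: Let $s\in H^0(X,\mathcal L)$ define $W$, and take general sections $g_1,g_2$ of $\mathcal L^2$. Then $sg_1g_2=0$ is a strict normal crossing divisor. For generic $\varepsilon$, the pencil $s^2+\varepsilon g_2+tg_1$ is a Lefschetz pencil, with smooth members at $t=0,\infty$. For $\varepsilon=0$, almost all its members are smooth.

Let $T=\mathbf P^1$ with coordinate $\tau$, and put $t=\tau^2-1$. For general constants $c_1,c_2$, consider the double covers of $X\times T\times\mathbf A^1$
$$Y_\alpha:\qquad y^2=s^2+c_\alpha t\,g_1+\varepsilon g_2 .$$
For $\varepsilon$ generic or zero, the nonzero critical values of $t$ for the two families are disjoint, and they avoid the branch points $-1,\infty$. Hence $Y=Y_1\times_{T\times\mathbf A^1}Y_2$ has smooth generic fibre over $\mathbf A^1$, and the part $Y'=\{\varepsilon=0,\ t\neq0\}$ of its special fibre is smooth.

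Let $F_\alpha$ be the anti-invariant part of the direct image of $\mathbf 1$ by $Y_\alpha\to T\times\mathbf A^1$. Let $\iota_\pm$ be the inclusions of $\tau=\pm1$. Put
$$C=\Psi\iota_+^*F_\alpha,\qquad \Phi_\alpha=\iota_+^*\Psi F_\alpha,$$
$$\Phi=\bigoplus_\pm\iota_\pm^*\Psi(F_1\otimes F_2),\qquad E=R\Gamma(T,\Psi(F_1\otimes F_2)).$$
The motive $C$ does not depend on $\alpha$.

The fibre of $Y_\alpha$ at $\tau=1$, $\varepsilon=0$ consists of two copies of $X$ glued along $W$, and its anti-invariant part is $h_c(U)$. This gives the maps $h_c(U)\to\Phi_\alpha\to C$. Restriction to the smooth locus of this fibre gives $C\to h(U)$, and the composite is the canonical map.

*i)* The generic fibre of $\iota_+^*F_\alpha$ is a Chow motive. Its cohomology is that of a rank one local system on a smooth affine variety, both with and without compact supports. It is therefore concentrated in degree $n$. By (P), the appropriate power of this motive vanishes, and we apply $\Psi$.

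*ii)* For generic $\varepsilon$, the complex $B(F_\alpha)$ on $T$ has only two cohomology sheaves. The sheaf $\mathcal H^n$ has no sections with finite support, and $\mathcal H^{n+1}$ is supported at the critical values. Now $B(\Phi_\alpha)$ is the hypercohomology of this complex on a disc, for $\varepsilon$ small. It vanishes above degree $n+1$.

*iii)* Put $u=y-s$ and $v=y+s$. The family defining $C$ is $uv=\varepsilon g_2$. Blowing up $\{u=\varepsilon=0\}$ makes it strictly semistable. Its components are then $X$ and the blow-up $X'$ of $X$ along $W\cap\{g_2=0\}$, and they meet along $W$. The inverse image of the old double locus is $X'-U$. The cohomology of $\Psi\mathbf 1$ on it is the cone of $h_c(U)\to h(X'-W)$, which is $n$-small. Since $\Psi\mathbf 1=\mathbf 1$ elsewhere, this settles the case of $C$.

Near $\tau=1$, the family defining $\Phi_\alpha$ is $uv=c_\alpha tg_1+\varepsilon g_2$. Its special fibre is smooth away from
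$$Z=\{u=v=t=g_1=0\}\simeq W\cap\{g_1=0\}.$$
Put $\varepsilon=\delta^2$ and blow up $Z$. The resulting family is strictly semistable, with a quadric bundle $D$ over $Z$ as exceptional divisor. The open part $D^\circ$ is the smooth hypersurface
$$u'v'=c_\alpha t'g_1'+g_2$$
in a vector bundle of rank $4$ over $Z$, with fibre coordinates $u',v',t',g_1'$. The cone of $h_c(U)\to\Phi_\alpha$ is a summand of the cone of $h(Z)\to h(D^\circ)$.

Stratify $D^\circ$ by $\{u'\neq0\}$, $\{u'=0,\ t'\neq0\}$ and $\{u'=t'=0\}$. Each stratum is an iterated bundle with fibres $\mathbf A^1$ or $\mathbf G_m$ over $Z$ or $Z\cap\{g_2=0\}$. So $h_c(D^\circ)$ is $n$-small, and by duality so is $h(D^\circ)$.

*iv)* The factorization is
$$\Phi_1\otimes\Phi_2\to\iota_+^*\Psi(F_1\otimes F_2)\to\Psi\iota_+^*(F_1\otimes F_2)\simeq C\otimes C .$$
The fibre $K$ of the restriction $E\to\Phi$ is a summand of $h_c(Y')$.

The motive $E$ is the limit of a summand of the motive of the generic fibre of $Y$. This summand has cohomology $H^*(T,F_1\otimes F_2)$. By (P), it is enough to show that this is concentrated in degree $2n+1$. By Poincaré duality, it is enough to show that $\mathcal H^n(F_1)\otimes\mathcal H^n(F_2)$ has no global section on $T$.

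On the $t$-line, the first local system has monodromy $-1$ at infinity. Its monodromy group is generated by the conjugates of loops around its finite critical values. These conjugates lift to loops on $T$ and act trivially on the second local system. So the monodromy group of the tensor product on $T$ contains $-1$. ◇

## 2 Polarized realizations

### 2.1 Definitions

Any finite set of smooth projective varieties is contained in a finite set $\mathcal S$ of the following kind. For each $X\in\mathcal S$ of dimension $n\geq1$, data as in Proposition 1.1 are fixed, and:

- $W$ belongs to $\mathcal S$;
- the terms of the weight complexes of the cones in *iii)* are summands of sums of objects $h(X')\otimes\mathbf L^j$, with $X'\in\mathcal S$ and $\dim X'<n$.

Such a set is built by descending induction on the dimension. We fix one, and put
$$A_0=\mathbf L\oplus\bigoplus_{X\in\mathcal S}h(X).$$
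Let $\mathcal A\subset\mathcal M$ be the full subcategory of summands of finite sums of objects $A_0^{\otimes p}\otimes A_0^{\vee\otimes q}$. The complexes $wC$ and $w\Phi_\alpha$ belong to $K^b(\mathcal A)$; the complexes $w\Phi$ and $wE$ need not.

**DEFINITION 2.1.** A *polarized realization* is an $\mathbf R$-linear tensor functor $\omega=\bigoplus\omega^j$ from $\mathcal A$ to real Hodge structures, graded by the weight and with the Koszul sign rule. We require $\omega(\mathbf L)=B(\mathbf L)$ and the following two conditions.

(R1) For each $X\in\mathcal S$ and each ample class $L$, the hard Lefschetz theorem and the Hodge–Riemann relations hold on $\omega(X):=\omega(h(X))$.

(R2) $b_m(\omega,M)\leq b_m(B,M)$ for all $m$ and all $M\in K^b(\mathcal A)$.

The functor $B$ is an example. We fix a polarized realization $\omega$ and write $\psi$ for the Poincaré pairing on $\omega(X)$. Let $\mathcal A_\omega$ be the quotient of $\mathcal A$ by the morphisms which $\omega$ kills. It is a rigid Krull–Schmidt tensor category, on which $\omega$ is faithful.

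Let $\sigma$ act on $\omega^j$ by $(-1)^j$. Define $\mathcal D(A,A')$ to be the set of linear maps $\omega(A)\to\omega(A')$ of the form
$$\operatorname{tr}_{N}\big((\sigma_N\otimes1)\circ\omega(g)\big),\qquad g:N\otimes A\to N\otimes A'\ \text{ in }\mathcal A_\omega, \tag{1}$$
where $\operatorname{tr}_N$ is the categorical partial trace. These maps are stable under sums (use $N\oplus N'$), and under composites and tensor products (use $N\otimes N'$). They include the morphisms of $\mathcal A_\omega$. They also include $\sigma_A$, obtained by taking for $g$ the symmetry of $A\otimes A$. Let $\mathcal D$ be the pseudo-abelian hull of the resulting rigid tensor category. Its morphisms are morphisms of Hodge structures.

### 2.2 The Lefschetz operator

**LEMMA 2.2.** *Let $X\in\mathcal S$ have dimension $n\geq1$. There are morphisms $a:h(X)\leftarrow h(W)$ and $b:h(X)\to h(W)\otimes\mathbf L$ in $\mathcal D$ such that $1=a\,i^*+i_*\,b$ on $\omega^j(X)$ for every $j\neq n$.*

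PROOF: Let $C^\bullet$ be the minimal model of $wC$ in $\mathcal D$. An indecomposable object of $\mathcal D$ is purely even or purely odd, because $\sigma$ is an involution in its local endomorphism ring.

A radical morphism $f$ is negligible: $fg$ is nilpotent for all $g$, hence has trace $0$. Modulo the tensor ideal of negligible morphisms, $C^\bullet$ therefore has zero differential.

Suppose that some $C^p$ has a nonzero summand $A$ of parity opposite to that of $n-p$. The power $\wedge^N$ or $\operatorname{Sym}^N$ which kills $C$ must then kill $A[-p]$ in the quotient category. But this power of $A[-p]$ has categorical dimension $\pm\binom{d+N-1}{N}\neq0$, where $d=\dim\omega(A)$. This is a contradiction.

So $C^p$ has the parity of $n-p$, and the differentials of $C^\bullet$ vanish. By (R2), $\omega(C^0)$ is concentrated in degree $n$.

The canonical map $h_c(U)\to h(U)$ is represented by the chain map
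$$[\,h(X)\xrightarrow{i^*}h(W)\,]\longrightarrow[\,h(W)\otimes\mathbf L\xrightarrow{i_*}h(X)\,]$$
which is the identity of $h(X)$ in position $0$. It is homotopic to a map which factors through $C^0$. Take for $(a,b)$ the homotopy. ◇

**PROPOSITION 2.3.** *For $X\in\mathcal S$, the Künneth projectors of $\omega(X)$ belong to $\mathcal D$, and each $\omega^j(X)$ has a polarization which belongs to $\mathcal D$.*

PROOF: Let $\mathcal E(X)=\bigoplus_r\mathcal D(h(X)\otimes\mathbf L^r,h(X))$, a subalgebra of $\operatorname{End}\omega(X)$. We prove the following by induction on $n=\dim X$.

> For each $j\leq n$, some $\theta_j\in\mathcal E(X)$ maps $\omega^{2n-j}(X)$ isomorphically onto $\omega^j(X)$ and vanishes in the other degrees.

Suppose this known for $X$, and let $L$ be any ample class. By Cayley–Hamilton, $\mathcal E(X)$ contains the Künneth projectors and the inverses of the isomorphisms $L^{n-j}$. It then contains $\Lambda$ and the projectors of the Lefschetz decomposition ([Kl68], §1.4). By (R1), it contains an operator $s_j$, supported in degree $j$, such that $\psi(\cdot,s_j\cdot)$ polarizes $\omega^j(X)$. This gives the proposition.

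The case $n=0$ is clear. Let $n\geq1$ and $L=[W]$. By induction there is $\lambda\in\mathcal E(W)$ with $\lambda L=1$ in degrees $\leq n-2$. For $u$ of degree $j<n$, Lemma 2.2 gives $i^*u=i^*a\,i^*u+L\,bu$. Hence $bu=\lambda(1-i^*a)i^*u$, and
$$r=a+i_*\lambda(1-i^*a)$$
satisfies $r\,i^*=1$ in degree $j$.

The transpose $r^t:\omega^{2n-j}(X)\to\omega^{2n-2-j}(W)$ is thus injective. Put $\theta_j=r\,s^W_{2n-2-j}\,r^t$. This is bijective from $\omega^{2n-j}(X)$ to $\omega^j(X)$, because a polarization is nondegenerate on every Hodge substructure. Finally, $\theta_n$ is the identity minus the other Künneth projectors. ◇

Let $G$ be the real affine supergroup of tensor automorphisms of $\omega$, viewed as a functor to super vector spaces. It is a closed subgroup of $GL(\omega(A_0))$. Write $G_0$ for its even part. Its Lie superalgebra $\mathfrak g$ consists of the natural superderivations of $\omega$. The Deligne torus maps to $G_0$, so $\mathfrak g_{\mathbf C}$ is graded by Hodge type.

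**COROLLARY 2.4.** *a) $G_0$ preserves degrees and is reductive.*

*b) For every nonzero $e:A\to\mathbf 1$ in $\mathcal A_\omega$, there is a nonzero object $Q'$ such that $Q'\otimes e$ has a section in $\mathcal A_\omega$.*

PROOF: *a)* By (1), $G_0$ commutes with $\mathcal D$. So it preserves degrees, and it preserves the polarizations up to powers of its character on $\omega(\mathbf L)$. It contains the Weil operator and the weight cocharacter. It is therefore stable under adjunction for a positive definite form, hence reductive.

*b)* By taking tensor products in Proposition 2.3, we find a polarization of $\omega^0(A^\vee)$ in $\mathcal D$. It is nonzero on $(e,e)$, since $e$ is a nonzero real class of type $(0,0)$. So there is $\gamma\in\mathcal D(\mathbf 1,A)$ with $e\gamma\neq0$.

Write $\gamma$ in the form (1). Then $e\gamma$ is the *ordinary* trace on $\omega(N)$ of the endomorphism $(1\otimes e)g$ of $N$. This endomorphism is therefore not nilpotent. By Fitting's lemma it is invertible on a nonzero summand $Q'$ of $N$, which gives the section. ◇

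## 3 Projective motives

Call a morphism of $\mathcal A_\omega$ *surjective* if its realization is. Call an object $P$ *projective* if $\operatorname{Hom}(P,-)$ takes surjective morphisms to surjections. If $P$ is projective, so is $P\otimes A$ for every $A$.

**LEMMA 3.1.** *For every $f:A\to A'$ in $\mathcal A_\omega$ there is $g:A''\to A$ with $\operatorname{Im}\omega(g)=\operatorname{Ker}\omega(f)$.*

PROOF: Let $I$ be a graded complement of $\operatorname{Ker}\omega(f)$. Let $m\geq1$ be the least integer such that $\mathbf R[S_m]$ does not act faithfully on $I^{\otimes m}$, and choose $c\neq0$ in the annihilator. After multiplying $c$ by a permutation, we may assume that its component $c_0$ on the stabilizer $S_{m-1}$ of the first place is nonzero. Put
$$g_0=(1\otimes f^{\otimes(m-1)})\circ c:\ A^{\otimes m}\longrightarrow A\otimes A'^{\otimes(m-1)} .$$
Then $(f\otimes1)g_0=c\,f^{\otimes m}=0$. For $u\in\operatorname{Ker}\omega(f)$ and $v\in I^{\otimes(m-1)}$ we have
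$$g_0(u\otimes v)=u\otimes f^{\otimes(m-1)}(c_0v).$$
The last factor is nonzero for some $v$, by minimality of $m$. The morphism $g:A^{\otimes m}\otimes A'^{\vee\otimes(m-1)}\to A$ adjoint to $g_0$ has the required image. ◇

**LEMMA 3.2.** *The category $\mathcal A_\omega$ has a nonzero projective object.*

PROOF: Let $V=\omega(A_0)$ have dimension $(p|q)$. Let $Q=S_\lambda A_0$, where $S_\lambda$ is the Schur functor of the rectangle with $p$ rows and $q$ columns. We use the following facts on $GL(V)$ ([BR87], [Se84], [Ka78]).

- Even equivariant maps between mixed tensor powers of $V$ are linear combinations of maps built from symmetries, evaluations and coevaluations. They therefore come from $\mathcal A_\omega$.
- $S_\lambda V$ is simple and typical, hence a projective $GL(V)$-module.
- A Schur functor kills a space of dimension $(a|b)$ if and only if its diagram contains the rectangle with $a+1$ rows and $b+1$ columns.

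*a) For every $Q'\neq0$, the object $Q$ is a summand of some $Q'\otimes A$.* Write $Q'\oplus Q''=R$, where $R$ is a sum of mixed tensor powers of $A_0$. Choose a rectangle $\nu$ with $S_\nu Q''=0$ and $S_\nu R\neq0$. Expanding $S_\nu(Q'\oplus Q'')$ shows that $S_\nu R$ is a summand of some $Q'\otimes A$. The evaluation $Q\otimes(S_\nu R)^\vee\otimes S_\nu R\to Q$ has a $GL(V)$-equivariant section, and this section comes from $\mathcal A_\omega$.

By Corollary 2.4, it follows that $e\otimes Q$ has a section for every nonzero $e$ with target $\mathbf 1$.

*b) $Q$ is projective.* Let $f:A\to A'$ be surjective. Apply Lemma 3.1 to
$$(f\otimes1,-\mathrm{coev}):(A\otimes A'^\vee)\oplus\mathbf 1\longrightarrow A'\otimes A'^\vee .$$
We obtain a nonzero $e:A''\to\mathbf 1$ such that $\mathrm{coev}\circ e$ factors through $f\otimes1$. A section of $e\otimes Q$ then gives a section $s$ of $f\otimes Q$. Any morphism $g:Q\to A'$ lifts to $A$ as the composite
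$$Q\xrightarrow{\mathrm{coev}\otimes1}Q\otimes Q^\vee\otimes Q\xrightarrow{g\otimes1}A'\otimes Q^\vee\otimes Q\xrightarrow{s}A\otimes Q^\vee\otimes Q\xrightarrow{1\otimes\mathrm{ev}}A.\qquad ◇$$

**PROPOSITION 3.3.** *a) If $P$ is projective, every even $G$-equivariant map $\omega(P)\to\omega(A)$ comes from $\mathcal A_\omega$.*

*b) If $\omega(A)$ is a projective $G$-module, then $A$ is projective.*

PROOF: *a)* By rigidity, the algebra of functions on $G$ is the coend $\int^A\omega(A)^\vee\otimes\omega(A)$ (cf. [D90]). Its dual is the algebra of all natural linear endomorphisms of $\omega$. A $G$-equivariant map therefore commutes with these endomorphisms.

We may assume that $P$ is indecomposable. No radical morphism to $P$ is surjective, since it would split. As $\omega(P)$ is finite-dimensional, it is not the sum of the images of radical morphisms. So $\omega$ maps onto the simple functor $\operatorname{Hom}(P,-)/\mathrm{rad}$.

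By Lemma 3.1, $\omega$ is a filtered colimit of functors $\operatorname{Hom}(A,-)$. Cofiltered limits of finite-dimensional spaces are exact, so the preceding map lifts to $\pi:\omega\to\operatorname{Hom}(P,-)$. Since $\operatorname{End}(P)$ is local, there is $u\in\omega(P)$ with $\pi(u)=1_P$.

For $v\in\omega(P)$, the formula $z\mapsto\omega(\pi z)(v)$ defines a natural endomorphism of $\omega$ which sends $u$ to $v$. An equivariant map $g$ commutes with it, so $g(v)=\omega(\pi(gu))(v)$. Thus $g=\omega(\pi(gu))$.

*b)* Let $Q\neq0$ be projective. The evaluation $A\otimes Q^\vee\otimes Q\to A$ has a $G$-equivariant section. By duality this section is an equivariant endomorphism of $\omega(A\otimes Q)$, so by *a)* it comes from $\mathcal A_\omega$. Hence $A$ is a summand of a projective object. ◇

## 4 Odd derivations

A homogeneous element $x\in\mathfrak g_{\mathbf C}$ of odd degree kills $\omega(\mathbf L)$. It therefore commutes with $L$, $i^*$ and $i_*$, and it satisfies
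$$\psi(xu,v)+(-1)^{\deg u}\psi(u,xv)=0. \tag{2}$$
By $\mathfrak{sl}_2$-theory, an operator of negative degree commuting with $L$ is zero. So the odd part of $\mathfrak g$ has positive degrees. The even part has degree $0$ by Corollary 2.4. Consequently *any two odd elements anticommute*.

### 4.1 Their degree

The following argument uses a tensor square to push a class outside the permitted weights, in the spirit of [D80], §1.8.

**PROPOSITION 4.1.** *The odd part of $\mathfrak g$ is its part $\mathfrak g_1$ of degree $1$.*

PROOF: Suppose that $x\neq0$ has odd degree $r\geq3$. As $x^2=0$, the formula $H=\operatorname{Ker}x/\operatorname{Im}x$ defines a tensor functor from $\mathcal A$ to graded vector spaces.

Choose $X\in\mathcal S$ of least dimension $n$ on which $x$ acts nontrivially. Then $x$ vanishes on $\omega(W)$ and on the terms of the weight complexes of the cones in Proposition 1.1 *iii)*. By (2), if the image of $x$ meets degree $m$, it also meets degree $2n+r-m$. So there is a homogeneous $u\in\omega(X)$ such that $xu\neq0$ and $\deg xu\geq n+2$.

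*a) Two classes in position $-1$.* Represent $w\Phi_\alpha$ by a complex which contains $[h(X)\to h(W)]$ as a termwise split subcomplex in positions $0,1$, and whose quotient is the weight complex of the cone. Since $i^*xu=xi^*u=0$, the element $xu$ is a cycle. By (R2) and Proposition 1.1 *ii)*, it is a boundary: $xu=dy_\alpha$, with $y_\alpha$ homogeneous in position $-1$. In that position $x$ acts by zero. So $y_\alpha$ defines a class in $H^{-1}(H(w\Phi_\alpha))$.

Let $y'_\alpha$ be the image of $y_\alpha$ under a chain map
$$w\Phi_\alpha\longrightarrow w\,h(U)=[\,h(W)\otimes\mathbf L\to h(X)\,].$$
On $h(X)$ this chain map has the form $1+ai^*+i_*b$, with $a,b$ in $\mathcal A$. It fixes $xu$, because $x$ vanishes on $\omega(W)$. Hence $i_*y'_\alpha=xu$, so $y'_\alpha\neq0$. Since $y'_\alpha$ lies in the first term of the complex, where $H=\omega$, its class in $H^{-1}(H(w\,h(U)))$ is nonzero.

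*b) Their product.* Extend $H$ to $\mathcal M$ by left Kan extension:
$$\widetilde H(A)=\int^{A'\in\mathcal A}\operatorname{Hom}(A',A)\otimes H(A').$$
This functor is additive and lax symmetric monoidal. It agrees with $H$ on the full subcategory $\mathcal A$. We apply it termwise to complexes.

The product $y_1y_2$ maps to a class in $H^{-2}(\widetilde H(w\Phi))$. Since $H^{-1}(\widetilde H(wK))=0$, this class lifts to
$$z\in H^{-2}(\widetilde H(wE)).$$
Both the position and the degree of $z$ are even. Its $N$-th external power $z^N$ is therefore invariant under $S_N$. But the symmetrizer is null-homotopic on $(wE)^{\otimes N}$, so $z^N=0$.

On the other hand, the map $E\to\Phi\to C\otimes C\to h(U)\otimes h(U)$ sends $z$ to $y_1'y_2'$. All external powers of this class are nonzero, because $H$ is a tensor functor on $\mathcal A$. This is a contradiction. ◇

### 4.2 The Kähler identities

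Let $x\in\mathfrak g_{1,\mathbf C}$ be nonzero and of pure Hodge type, and let $\bar x$ be its conjugate. The subquotient
$$\omega_x(A)=(\operatorname{Ker}x\cap\operatorname{Ker}\bar x)/\operatorname{Im}x\bar x$$
of $\omega(A)_{\mathbf C}$ is defined over $\mathbf R$ and carries a Hodge structure. The Hodge theory below parallels that of [GN90], §4.

**PROPOSITION 4.2.** *The functor $\omega_x$ is a polarized realization, whose complexification is the cohomology of $x$. For every $M\in K^b(\mathcal A_\omega)$ and every $m$,*
$$b_m(\omega_x,M)\leq b_m(\omega,M).$$

PROOF: *a) The adjoint of $x$.* Let $X\in\mathcal S$ and let $L$ be ample. Let $J$ be the Weil operator, $\rho=e^Le^{-\Lambda}e^L$ the Weyl element, and $\eta$ the operator $(-1)^{j(j+1)/2}$ in degree $j$. Put $*=\rho J\eta$; this is Weil's formula for the Hodge star. By (R1), $\langle u,v\rangle=\psi(u,*\bar v)$ is a positive definite hermitian form.

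By (2), the adjoint of $x$ is given, for $v$ of degree $j+1$, by
$$\overline{x^*v}=(-1)^{j+1}*^{-1}x*\bar v=J^{-1}\rho^{-1}x\rho J\,\bar v .$$
Since $x$ has degree $1$ and commutes with $L$, we have $\rho^{-1}x\rho=\pm[\Lambda,x]$. This operator has pure Hodge type. So there is $c\neq0$ with
$$x^*=c\,[\Lambda,\bar x],\qquad \bar x^*=\bar c\,[\Lambda,x].$$

*b) The $\partial\bar\partial$-lemma.* Write $\{\,,\}$ for the anticommutator, and put $\Delta=\{x,x^*\}$. Applying $\operatorname{ad}\Lambda$ to $x^2=\bar x^2=\{x,\bar x\}=0$ gives
$$\{\bar x,x^*\}=\{x,\bar x^*\}=0,\qquad\{\bar x,\bar x^*\}=-(\bar c/c)\,\Delta .$$
Hence $\Delta$ commutes with $x,\bar x,x^*,\bar x^*$, and $\mathcal H=\operatorname{Ker}\Delta$ is their common kernel. On $\mathcal H^\perp$ the operator $\bar x$ is acyclic. Moreover $x$ is acyclic on $\operatorname{Ker}\bar x\cap\mathcal H^\perp$, with homotopy $\Delta^{-1}x^*$. Thus $\mathcal H^\perp$ is free over the exterior algebra on $x,\bar x$.

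So $\omega(X)_{\mathbf C}$ is the sum of a trivial module and a free module. This property passes to tensor products, duals and summands, hence to every $\omega(A)_{\mathbf C}$. It follows that the complexification of $\omega_x$ is naturally isomorphic to the cohomology of $x$, and also to that of $\bar x$. In particular $\omega_x$ is a tensor functor.

The span of $x,\bar x,x^*,\bar x^*$ is stable under $\operatorname{ad}L$ and $\operatorname{ad}\Lambda$. So $\mathcal H$ is a real Hodge substructure stable under $L$ and $\Lambda$. It is isomorphic to $\omega_x(X)$, compatibly with $L$ and $\psi$. This proves (R1).

*c) The inequality.* Give $\omega(M)_{\mathbf C}$ its total grading and the differential $d\pm x$, with the sign depending on the position. Filtering by the degree shows that its $m$-th cohomology has dimension at most $b_m(\omega,M)$. Consider the morphisms of complexes
$$(\omega(M)_{\mathbf C},\,d\pm x)\longleftarrow(\operatorname{Ker}\bar x,\,d\pm x)\longrightarrow(\omega_x(M)_{\mathbf C},\,d).$$
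The cokernel of the first and the kernel of the second are isomorphic to $\operatorname{Im}\bar x$, on which $x$ is acyclic. So both are quasi-isomorphisms. This proves the inequality, and (R2) follows. ◇

## 5 The De Rham realization

**THEOREM 5.1.** *Let $\omega$ be a polarized realization. A bounded complex $M$ in $\mathcal A_\omega$ with $\omega(M)$ exact is contractible.*

PROOF: We use induction on $\dim\omega(A_0)$. We may take $M$ minimal, and must show that $M=0$.

Let $x\in\mathfrak g_{1,\mathbf C}$ be nonzero and of pure Hodge type. Then $\dim\omega_x(A_0)<\dim\omega(A_0)$, and $\omega_x(M)$ is exact by Proposition 4.2. So the image of $M$ in $\mathcal A_{\omega_x}$ is contractible. This image is still minimal, because $\mathcal A_\omega\to\mathcal A_{\omega_x}$ is full. It is therefore zero: $x$ is acyclic on each $\omega(M^a)_{\mathbf C}$.

The points of $\mathbf P(\mathfrak g_{1,\mathbf C})$ which are not acyclic on $\omega(M^a)_{\mathbf C}$ form a closed subset, stable under the Deligne torus. This subset has no fixed point, so it is empty. A finite graded module over an exterior algebra on which every nonzero linear form is acyclic is free ([AAH00], §3). So $\omega(M^a)$ is free over the exterior algebra on $\mathfrak g_1$. This also holds, trivially, when $\mathfrak g_1=0$.

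Consider a surjection of $G$-modules onto $\omega(M^a)$. Its even $\mathfrak g_1$-linear sections form a nonempty affine space. The reductive group $G_0$ fixes one of them, and by Proposition 4.1 that section is $G$-equivariant. So $\omega(M^a)$ is a projective $G$-module, and $M^a$ is projective by Proposition 3.3.

If $M\neq0$, the differential into its last nonzero term is surjective, hence split. This contradicts minimality. ◇

PROOF OF THEOREM B: Choose $\mathcal S$ so that $\mathcal A$ contains the terms of the complex, and apply Theorem 5.1 to $\omega=B$. This gives a contraction with real coefficients. The equations $dh+hd=1$ are linear. So a complex with rational coefficients has a contraction with rational coefficients. ◇

PROOF OF THEOREM A: The implications a) ⇒ b) ⇒ c) are clear. Assume c).

Every Chow motive is a summand of a twist of some $h(X)$. So any endomorphism of a Chow motive which induces the identity on cohomology is invertible. Applied to the zero endomorphism, this gives (P).

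Let $M\in\mathbf{DM}_{\rm gm}(k)$ have zero De Rham realization. It is defined over a finitely generated field, which embeds in $\mathbf C$. Extension of the base field commutes with the realization, and with rational coefficients it is conservative. So we may assume that $k=\mathbf C$, and then $B(M)=0$.

Let $M^\bullet\in K^b(\mathrm{Chow})$ be the weight complex of $M$. By §1.1, its realization is exact. By Theorem B, it has a contraction modulo homological equivalence, which we lift to correspondences $h$. The chain endomorphism $dh+hd$ of $M^\bullet$ induces the identity on the cohomology of each term, so it is an automorphism. It is also null-homotopic. Hence $M^\bullet$ is contractible, and $M=0$. ◇

We now return to the action of correspondences on differential forms.

**COROLLARY 5.2.** *Each of the following statements, made for all smooth projective complex varieties $X$, implies that the De Rham realization is conservative on $\mathbf{DM}_{\rm gm}(k)$ for every field $k$ of characteristic $0$.*

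*a) (Nilpotence conjecture.) Every homologically trivial element of $CH^{\dim X}(X\times X)_{\mathbf Q}$ is nilpotent.*

*b) (Generalized Bloch conjecture.) Every element of $CH^{\dim X}(X\times X)_{\mathbf Q}$ which kills $H^0(X,\Omega^p_X)$ for all $p\geq0$ acts nilpotently on $CH_0(X)_{\mathbf Q}$.*

PROOF: Statement *a)* implies condition c) of Theorem A. We recall the classical deduction of *a)* from *b)*, by induction on $n=\dim X$.

Let $f$ be homologically trivial. By *b)*, some power $f^N$ kills $CH_0(X)_{\mathbf Q}$. By [BS83], $f^N$ is supported on $D\times X$ for a divisor $D$. So $f^N=\alpha\beta$ factors through a twist of the motive of a resolution of $D$. The endomorphism $\beta f\alpha$ is homologically trivial, hence nilpotent by induction. Then $f^{N+1}=f\alpha\beta$ is nilpotent too. ◇

**REMARKS 5.3.**

*i)* Bondarko [B18] deduces from conservativity on $\mathbf{DM}_{\rm gm}(k)$ that numerical motives are Kimura-finite, and that zeta functions of varieties are rational over the Grothendieck ring of Chow motives. In characteristic $0$, both conclusions now follow from condition c) of Theorem A.

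*ii)* We do not obtain the standard conjectures. The argument eliminates odd derivations of degree at least $3$, but it does not show that $\mathfrak g_1=0$. The Kähler identities are what make this vanishing unnecessary.

## Bibliography

[A07] Ayoub, J. — Les six opérations de Grothendieck et le formalisme des cycles évanescents dans le monde motivique II, *Astérisque*, **315** (2007).

[A07b] Ayoub, J. — The motivic vanishing cycles and the conservation conjecture, in *Algebraic cycles and motives I*, London Math. Soc. Lecture Note Ser., **343** (2007).

[A10] Ayoub, J. — Note sur les opérations de Grothendieck et la réalisation de Betti, *J. Inst. Math. Jussieu*, **9** (2010).

[A17] Ayoub, J. — Motives and algebraic cycles: a selection of conjectures and open questions, in *Hodge theory and $L^2$-analysis*, Adv. Lect. Math., **39** (2017).

[A18] Ayoub, J. — Topologie feuilletée et la conservativité des réalisations classiques en caractéristique nulle, preprint (2018).

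[AAH00] Aramova, A., Avramov, L., Herzog, J. — Resolutions of monomial ideals and cohomology over exterior algebras, *Trans. Amer. Math. Soc.*, **352** (2000).

[Ao20] Aoki, K. — The weight complex functor is symmetric monoidal, *Adv. Math.*, **368** (2020).

[B10] Bondarko, M. — Weight structures vs. $t$-structures; weight filtrations, spectral sequences, and complexes (for motives and in general), *J. K-Theory*, **6** (2010).

[B18] Bondarko, M. — Conservativity of realizations implies that numerical motives are Kimura-finite and motivic zeta functions are rational, arXiv:1807.10791.

[BEO23] Benson, D., Etingof, P., Ostrik, V. — New incompressible symmetric tensor categories in positive characteristic, *Duke Math. J.*, **172** (2023).

[BR87] Berele, A., Regev, A. — Hook Young diagrams with applications to combinatorics and to representations of Lie superalgebras, *Adv. Math.*, **64** (1987).

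[BS83] Bloch, S., Srinivas, V. — Remarks on correspondences and algebraic cycles, *Amer. J. Math.*, **105** (1983).

[C21] Coulembier, K. — Monoidal abelian envelopes, *Compositio Math.*, **157** (2021).

[D80] Deligne, P. — La conjecture de Weil II, *Publ. Math. IHÉS*, **52** (1980).

[D90] Deligne, P. — Catégories tannakiennes, in *The Grothendieck Festschrift II*, Progr. Math., **87** (1990).

[DGMS75] Deligne, P., Griffiths, P., Morgan, J., Sullivan, D. — Real homotopy theory of Kähler manifolds, *Invent. Math.*, **29** (1975).

[DS05] Duflo, M., Serganova, V. — On associated variety for Lie superalgebras, arXiv:math/0509198.

[GN90] Guillén, F., Navarro Aznar, V. — Sur le théorème local des cycles invariants, *Duke Math. J.*, **61** (1990).

[H00] Huber, A. — Realization of Voevodsky's motives, *J. Algebraic Geom.*, **9** (2000); corrigendum, **13** (2004).

[Ka78] Kac, V. — Representations of classical Lie superalgebras, in Lecture Notes in Math., **676** (1978).

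[Kl68] Kleiman, S. — Algebraic cycles and the Weil conjectures, in *Dix exposés sur la cohomologie des schémas*, North-Holland (1968).

[LW07] Lecomte, F., Wach, N. — Le complexe motivique de De Rham, arXiv preprint (2007).

[OS20] O'Sullivan, P. — Super Tannakian hulls, arXiv:2012.15703.

[Se84] Sergeev, A. — The tensor algebra of the identity representation as a module over the Lie superalgebras $\mathfrak{Gl}(n,m)$ and $Q(n)$, *Mat. Sb.*, **123** (1984).

[V00] Voevodsky, V. — Triangulated categories of motives over a field, in *Cycles, transfers, and motivic homology theories*, Ann. of Math. Stud., **143** (2000).

[W15] Wildeshaus, J. — Weights and conservativity, arXiv:1509.03532.
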